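# Boundedness and sharp decay of linear waves on extremal Kerr black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the scalar wave equation on extremal Kerr are bounded and decay, with no symmetry assumption. The rates are $\tau^{-1/2}$ in the whole exterior, including the event horizon, and $\tau^{-1}$ on compact sets away from the horizon. The constants are uniform over the full range $|a|\le M$. On extremal Kerr both rates are sharp, and for generic data the $j$-th transversal derivative on the horizon attains the size $\tau^{j-1/2}$.

## 1. Introduction

### 1.1. Previous results

For subextremal Kerr, $|a|<M$, boundedness and decay for $\Box\psi=0$ are due to Dafermos, Rodnianski and Shlapentokh-Rothman [DRS]. Sharp tails are in [Hi, AAG]. These estimates are not uniform as $|a|\to M$. The best results for rotating extremal black holes are the following.

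- Aretakis [Ar1, Ar2] proved decay and a horizon instability for *axisymmetric* solutions on extremal Kerr.
- Teixeira da Costa [TdC] proved mode stability, away from the frequency zero and the superradiant threshold.
- Gajic [Ga1] obtained precise tails and a stronger instability for solutions with *finitely many azimuthal modes*, *assuming* that they are integrable in time. His rates were predicted in [GA, CGZ].
- Fang, Giorgi and Wan [FGW] proved decay at the rate $\tau^{-(1-\delta)/2}$ without symmetry on extremal *Kerr–Newman* with $|a|\ll M$.

On extremal Kerr itself, even pointwise boundedness of general solutions has remained open; see [AKU], and [Da, Ga2] for context. The obstacle is the sum over azimuthal modes, where trapping, superradiance and the loss of red-shift are coupled.

### 1.2. Results

Normalize $M=1$ and $0\le a\le1$. Put $\kappa=\sqrt{1-a^2}$, $r_\pm=1\pm\kappa$ and $\Delta=(r-r_+)(r-r_-)$. Fix a smooth $h$ with $|h|\le1$, $h=-1$ for $r\le3$ and $h=1$ for $r\ge4$. From Boyer–Lindquist coordinates $(t,r,\theta,\phi)$ define
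$$\tau=t-\int_3^r\frac{h\,(r^2+a^2)}{\Delta}dr,\qquad \varphi=\phi-\int_3^r\frac{ha}{\Delta}dr,\qquad t_*=t+\int_3^r\frac{2r}{\Delta}dr .$$
Thus $\tau$ is advanced time near the horizon and retarded time near infinity. The coordinates $(\tau,r,\theta,\varphi)$ are regular across the future horizon. The level sets of $t_*$ are spacelike, and $\tau\le t_*+1$. Let
$$\xi=1/r\in I=[0,\xi_+],\qquad \xi_+=1/r_+,\qquad \zeta=\operatorname{dist}(\xi,\partial I).$$

Fix $r_0\ge5$. We consider solutions of $\Box\psi=0$ whose data $(\psi,\partial_t\psi)$ on $\{t_*=0,\ r\ge r_+\}$ are smooth and supported in $r\le r_0$. The data need not vanish at the horizon. Let $\mathcal I_N$ be their $H^N([r_+,r_0]\times S^2)$ norm.

**Theorem 1.** *Let $j\ge0$, and let $Z$ be a product of copies of $\partial_\tau$ and rotation fields of $S^2_{\theta,\varphi}$. There are $N$ and $C$, independent of $a\in[0,1]$ and of the data, such that for $\tau\ge2$ and $r\ge r_+$,*
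$$|\partial_\xi^jZ(r\psi)|\le C\,\mathcal I_N\;\tau^{j-\frac12}\,(1+\zeta\tau)^{-j-\frac12}\,\log\big(3+\min\{\zeta\tau,1/\zeta\}\big).$$

In particular $|\psi|\le C\mathcal I_N\,r^{-1}\tau^{-1/2}$ everywhere. On compact subsets of $\{r>r_+\}$ all derivatives are $O(\tau^{-1})$, which gives integrated local energy decay. Integrating the estimate also bounds the non-degenerate energy:
$$\sup_{\tau\ge2}\int_{I\times S^2}|(\partial_\xi,\partial_\tau,\nabla_{S^2})(r\psi)|^2+\int_2^\infty\!\!\int_{I\times S^2}|r\psi|^2\le C\,\mathcal I_N^2 .$$

Write $\psi_m$ for the $e^{im\varphi}$ component of $\psi$.

**Theorem 2.** *Let $a=1$ and $|m|\ge2$. There is a nonzero continuous linear functional $\mathfrak h_m$ of the data such that, if $\mathfrak h_m\ne0$, then for all $j\ge0$ and $1<r_1<r_2$,*
$$\limsup_{\tau\to\infty}\tau^{\frac12-j}\big\|\partial_r^j\psi_m|_{r=1}\big\|_{L^2(S^2)}>0,\qquad \limsup_{\tau\to\infty}\tau\,\|\psi_m\|_{L^2([r_1,r_2]\times S^2)}>0 .$$

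So the $\tau^{1/2}$ growth found conditionally in [Ga1] does occur, and by Theorem 1 summing over $m$ produces nothing worse. Our estimates lose finitely many derivatives. We do not address energy boundedness without this loss.

### 1.3. Method and inputs

We follow the scheme of Christiansen, Datchev and Yang [CDY]. Late-time behavior is read off from the resolvent at a threshold, while at high energy *any polynomial bound* suffices.

Their theorem does not apply directly. Our problem is not self-adjoint, and each $m$ has a second threshold at $\omega=am/(2r_+)$. We therefore work on the real axis with symbol bounds, as in [Hi]. Allowing polynomial losses removes the need to analyze trapping.

The key new estimate is a bound on superradiant amplification that is uniform in $a$, $m$ and the angular eigenvalue (Proposition 4). It replaces the Whiting-type transformations of [Wh, SR, TdC]. Continuation of the radial equation to complex $r$, or past the horizons, also appears in [AMPW, PV]. The link between scattering and monodromy is developed in [CLMR]. As in [Ga2], we reach extremality as a limit of uniform estimates.

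Besides local energy estimates, we use two known facts.

**(S)** For each $a<1$, $\psi$ is bounded on $\{t_*\ge0,\ r\ge r_+\}$. On bounded ranges of $r\ge r_+$, it and all its derivatives are $O(\tau^{-5/4})$. This follows by interpolating between the higher-order energy bounds and the local $\tau^{-3/2+\delta}$ decay of [DRS, §3]. No uniformity in $a$ is needed.

**(O)** For $\omega\ne0$ with $\operatorname{Im}\omega\ge0$, the homogeneous form of equation (2.1) below has solutions asymptotic to $e^{\pm i\omega r}r^{\pm2i\omega-1}$ as $r\to+\infty$. The solution with the upper sign is called *outgoing*, and it depends continuously on $(\omega,\lambda)$. For $\omega>0$ its asymptotics hold, and may be differentiated, in $0\le\arg r\le\pi$. See [Ol, Ch. 7, §§1–2].

## 2. The radial equation

In §§2–4 we assume $a<1$ and $\omega\in\mathbb R\setminus\{0\}$. Put
$$K=(r^2+a^2)\omega-am,\qquad \sigma=K(r_+)=2r_+\omega-am .$$
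On functions proportional to $e^{-i\omega t+im\phi}$, the operator $(r^2+a^2\cos^2\theta)\Box$ equals $\partial_r\Delta\partial_r+K^2/\Delta-\mathcal A$, where
$$\mathcal A=-\Delta_{S^2}+a^2\omega^2\sin^2\theta-2am\omega=-\tfrac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\big(\tfrac m{\sin\theta}-a\omega\sin\theta\big)^2 .$$
For fixed $m$, the eigenvalues $\lambda$ of $\mathcal A$ are simple and nonnegative, and $\sqrt\lambda\ge|m|-|\omega|$. We use the radial equation in three forms. The first is
$$(\Delta R')'+(K^2/\Delta-\lambda)R=F. \tag{2.1}$$

For the second, put $\Phi=\int_3^rhK\Delta^{-1}dr$, $R=e^{i\Phi}\xi W$ and $F=e^{i\Phi}\xi f$. Then
$$PW:=(pW_\xi)_\xi-2iqW_\xi-iq_\xi W+(c-\lambda)W=f, \tag{2.2}$$
where $p=\xi^4\Delta$, $q=h\xi^2K$ and $c=-2\xi+2a^2\xi^2+(1-h^2)K^2/\Delta$. These coefficients are smooth on $I$. For $W\in C^\infty(I)$, integration by parts gives
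$$\omega|W(0)|^2+\xi_+^2\sigma|W(\xi_+)|^2=\operatorname{Im}\int_I\bar Wf\,d\xi. \tag{2.3}$$

For the third, put $y=\int_3^r\Delta^{-1/2}dr$, $u=\Delta^{1/4}R=p^{1/4}e^{i\Phi}W$ and $g=p^{1/4}e^{i\Phi}f$. Then
$$u_{yy}+Vu=g,\qquad V=\frac{K^2+\kappa^2/4}{\Delta}-\lambda-\frac14. \tag{2.4}$$

**Endpoints.** We label the endpoints $\xi=0$ and $\xi=\xi_+$ by $\infty$ and $H$. Near either one, in the variable $\zeta$, equation (2.2) reads
$$pW_{\zeta\zeta}+\beta W_\zeta+\tilde cW=f,\qquad \beta=p_\zeta-2i\xi^2K,\qquad \tilde c=c-\lambda-iq_\xi . \tag{2.5}$$
At the two endpoints $\beta$ equals $-2i\omega$ and $2\xi_+^2(\kappa-i\sigma)$ respectively. So $\beta+jp_\zeta\ne0$ there for all $j\ge0$, and a formal power series solution exists with any prescribed endpoint value.

Sum this series by Borel's lemma. The remaining error is flat and can be removed by variation of constants from the endpoint, because the homogeneous solutions and their derivatives grow at most polynomially in $1/\zeta$. Thus *for smooth $f$ there is a solution, smooth up to a given endpoint, with any prescribed value there.*

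Complex conjugation changes $(\omega,m)$ to $(-\omega,-m)$, so we assume $\omega>0$ through §4. For $\sigma\ne0$, let $W_\infty$ and $W_H$ be homogeneous solutions, smooth at the indicated endpoint, with
$$\omega|W_\infty(0)|^2=1,\qquad \xi_+^2|\sigma||W_H(\xi_+)|^2=1.$$
Denote their other forms by $R_\infty,R_H$ and $u_\infty,u_H$. Then $R_\infty$ is a multiple of the outgoing solution.

The flux $\mathcal J(R)=\Delta\operatorname{Im}(\bar RR')$ of a homogeneous solution is constant on any real interval avoiding $r_\pm$. We have $\mathcal J(R_\infty)=1$ and $\mathcal J(R_H)=-\operatorname{sgn}\sigma$. Hence there are constants $A,B$ with
$$R_H=AR_\infty+B\bar R_\infty,\qquad |A|^2-|B|^2=-\operatorname{sgn}\sigma,\qquad \pm R_\infty=\bar AR_H-B\bar R_H. \tag{2.6}$$

**Weights.** Let
$$\varepsilon_\infty=\min(1,|\omega|),\qquad \varepsilon_H=\min(1,\kappa+|\sigma|),\qquad \Lambda=2+|\omega|+|m|+\sqrt\lambda .$$
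On each half of $I$, let $\varepsilon$ be the value belonging to the adjacent endpoint. Define
$$\varrho=\zeta+\varepsilon,\qquad d=\log\big(3+\min\{\zeta/\varepsilon,1/\zeta\}\big),$$
$$\|W\|_{X_j}=\sum_{i\le j}\sup_I\varrho^{i+\frac12}d^{-1}|\partial_\xi^iW|,\qquad \|f\|_{Y_j}=\sum_{i\le j}\int_I\varrho^{i-\frac12}\,d\,|\partial_\xi^if|\,d\xi .$$
Sobolev embedding on intervals of length comparable to $\varrho$ gives
$$\varrho^{i+\frac12}|\partial_\xi^if|\le C_i\|f\|_{Y_{i+1}}. \tag{2.7}$$

We write $G_1\preceq G_2$ if $G_1\le\Lambda^NG_2$, with $N$ independent of $a,\omega,m,\lambda$ and of the functions involved. We write $G_1\asymp G_2$ if this holds in both directions. Constants $C$ are independent of the same parameters.

**Proposition 3.** *$P$ is bijective on $C^\infty(I)$, and $\|W\|_{X_j}\preceq\|PW\|_{Y_{j+2}}$ for each $j$.*

## 3. A uniform bound on superradiance

**Proposition 4.** *If $\sigma<0<\omega$, then $|B|\ge\frac12e^{-2\pi}(1-e^{-4\pi\omega})|A|$.*

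*Proof.* Put $b=2\omega$. For a homogeneous solution $R$ on $(r_+,\infty)$, let $R^\flat$ be its analytic continuation to $(-\infty,r_-)$ through the upper half-plane.

*Step 1: the continued fluxes.* By (O) and $|r^{ib}|=e^{-\pi b}$ on the negative axis, $\mathcal J(R_\infty^\flat)=e^{-2\pi b}$.

Let $\gamma_\pm=-K(r_\pm)/(2\kappa)$. Then $\gamma_+>0$ and $\gamma_-=\gamma_++b$. Near $r_+$, the solution $R_H$ is $(r-r_+)^{i\gamma_+}$ times a holomorphic function. Its flux on either side of $r_+$ is $2\kappa\gamma_+\lim|R_H|^2$. So its flux on $(r_-,r_+)$ is $e^{-2\pi\gamma_+}$.

Near $r_-$ it is a combination of Frobenius solutions with leading terms $c_1(r-r_-)^{-i\gamma_-}$ and $c_2(r-r_-)^{i\gamma_-}$. The cross terms do not contribute to the flux, so
$$2\kappa\gamma_-(|c_1|^2-|c_2|^2)=e^{-2\pi\gamma_+}.$$
Passing above $r_-$ gives
$$\mathcal J(R_H^\flat)=2\kappa\gamma_-\big(e^{2\pi\gamma_-}|c_1|^2-e^{-2\pi\gamma_-}|c_2|^2\big)\ge e^{2\pi(\gamma_--\gamma_+)}=e^{2\pi b}. \tag{3.1}$$

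*Step 2: reduction to the monodromy.* Write $R_\infty^\flat=e^{-\pi b}U$, so that $\mathcal J(U)=1$. Continuation preserves the Wronskian $[R_1,R_2]=\Delta(R_1R_2'-R_1'R_2)$, and $[\bar R,R]=2i\mathcal J(R)$. Hence
$$(\bar R_\infty)^\flat=\Theta U+e^{\pi b}\bar U$$
for some $\Theta\in\mathbb C$. Now (2.6) and (3.1) give
$$|e^{-\pi b}A+\Theta B|^2\ge e^{2\pi b}(1+|B|^2)=e^{2\pi b}|A|^2 .$$
Therefore
$$|\Theta||B|\ge(e^{\pi b}-e^{-\pi b})|A|. \tag{3.2}$$

Use the bases $(R_\infty,\bar R_\infty)$ and $(U,\bar U)$. By Schwarz reflection, continuation through the upper and lower half-planes has matrices
$$T_+=\begin{pmatrix}e^{-\pi b}&\Theta\\0&e^{\pi b}\end{pmatrix},\qquad T_-=\begin{pmatrix}e^{\pi b}&0\\\bar\Theta&e^{-\pi b}\end{pmatrix}.$$
The monodromy around both of $r_\pm$ is $\mathcal M=T_-^{-1}T_+$. Thus
$$|\Theta|^2=2\cosh2\pi b-\operatorname{tr}\mathcal M. \tag{3.3}$$

*Step 3: the trace.* Let $x=r-1$. Define $D_0,x_0>0$ by $D_0^2=am/\omega-2$ and $x_0^2=D_0^2+\kappa^2$. The condition $\sigma<0$ says that $D_0^2>2\kappa$. It also implies $m\ge1$ and $\omega\le m/2$. We compute $\mathcal M$ on the ellipse
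$$x=x_0\cos\vartheta+iD_0\sin\vartheta,\qquad D:=\sqrt\Delta=D_0\cos\vartheta+ix_0\sin\vartheta .$$
On it $x_\vartheta=iD$ and $D_\vartheta=ix$. With $\mu=(\lambda+\frac14)^{1/2}\ge m/2$, equation (2.4) becomes
$$u_{\vartheta\vartheta}=\Big(Q^2-\mu^2+\frac{\kappa^2}{4D^2}\Big)u,\qquad Q=\frac KD=\omega\,\frac{D^2+2x-D_0^2}{D}.$$
We have $|D|^2=D_0^2+\kappa^2\sin^2\vartheta$ and $\operatorname{Re}(x\bar D)=x_0D_0$. So
$$\operatorname{Re}Q=\frac{\omega D_0\,(2x_0+\kappa^2\sin^2\vartheta\cos\vartheta)}{D_0^2\cos^2\vartheta+x_0^2\sin^2\vartheta}>0,\qquad \int_0^{2\pi}\operatorname{Re}Q\,d\vartheta=2\pi b .$$
Next, $|x|\le x_0$, $|D|\ge D_0$, and $\omega^2x_0^2\le\omega(m-\omega)\le m^2/4$. Hence
$$|Q_\vartheta|=\omega\Big|x+\frac{D_0^2x-2\kappa^2}{D^2}\Big|\le\omega(2x_0+1)\le\tfrac32m .$$

Set $v=(u_\vartheta-Qu)/\mu$. Then
$$u_\vartheta=Qu+\mu v,\qquad v_\vartheta=-\mu u-Qv+\mu^{-1}\Big(\frac{\kappa^2}{4D^2}-Q_\vartheta\Big)u .$$
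The last coefficient has modulus at most $\frac2m(\frac18+\frac32m)\le4$. The terms $\mu v$ and $-\mu u$ cancel in the derivative of $|u|^2+|v|^2$. So the logarithmic derivative of $|(u,v)|$ is at most $\operatorname{Re}Q+2$.

The monodromy of this system is conjugate to $-\mathcal M$, the sign coming from $\Delta^{1/4}$. Thus $|\operatorname{tr}\mathcal M|\le2e^{2\pi b+4\pi}$. By (3.3), $|\Theta|\le2e^{\pi b+2\pi}$, and (3.2) finishes the proof. ∎

## 4. Proof of Proposition 3

Fix a large absolute integer $n$. The two *end zones* are $\{\zeta\le\varepsilon\Lambda^{-n}\}$. Let $J$ be the closed interval between them, with endpoints $y_H<0<y_\infty$ in the variable $y$. Exponents implicit in $\preceq$ may depend on $n$, but constants $C$ do not.

### 4.1. The end zones

On an end zone put $|W|_j=\sum_{i\le j}(\varepsilon\Lambda^{-n})^i\sup|\partial_\zeta^iW|$, and let $W_0$ be the endpoint value of $W$.

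**Lemma 5.** *A smooth solution of (2.5) on an end zone satisfies*
$$\sup|W_\zeta|\le C\varepsilon^{-1}(\Lambda^2|W_0|+|f|_1),\qquad |W|_j\le C_j(|W_0|+|f|_j)\quad(j\ge1).$$

*Proof.* We have $\beta=O(\Lambda)$ and $\tilde c=O(\Lambda^2)$, with all derivatives. At the endpoint $|\beta|\ge\varepsilon/3$. So for large $n$, $|\beta|\ge\varepsilon/4$ and $\operatorname{Re}\beta=p_\zeta\ge0$ in the zone.

For $j\ge0$, the function $U=\partial_\zeta^{j+1}W$ solves
$$pU'+\beta_jU=G,\qquad \beta_j=\beta+jp_\zeta,\qquad G=\partial_\zeta^jf+\sum_{i\le j}c_{ij}\partial_\zeta^iW,$$
with $c_{ij}=O(\Lambda^2)$ in $C^1$. The function $U_1=U-G/\beta_j$ vanishes at $\zeta=0$ and solves $U_1'+(\beta_j/p)U_1=-(G/\beta_j)'$. Since $\operatorname{Re}\beta_j\ge0$, we get $|U_1|'\le|(G/\beta_j)'|$. Hence
$$|U(\zeta)|\le C_j\varepsilon^{-1}\Big(|G(0)|+\int_0^\zeta|G'|\Big).$$
The terms on the right that contain $U$ are bounded by $C_j\Lambda^2\varepsilon^{-1}\int_0^\zeta|U|$. Gronwall's inequality removes them at the cost of a factor $\exp(C_j\Lambda^{2-n})$. The case $j=0$ gives the first estimate, and induction on $j$ gives the second. ∎

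### 4.2. The middle zone

We have $p=\xi^2(1-r_+\xi)(1-r_-\xi)$ and $\kappa\le\varepsilon_H$. Hence, on $I$,
$$\zeta/4\le\sqrt p\le C\varrho,\qquad |p_\xi|+\kappa\xi^2\le C\varrho,\qquad |\xi^2K|\le C\Lambda\varrho .$$
On $J$ we also have $\zeta\asymp\varrho$. Writing $\|g\|=\int_J|g|\,dy$, it follows that on $J$
$$|V|\preceq1,\qquad |u|+|u_y|\asymp\varrho^{1/2}(|W|+\varrho|W_\xi|),\qquad \|g\|\preceq\|f\|_{Y_0}. \tag{4.1}$$

*The function $V$ first decreases and then increases on $(r_+,\infty)$.* Indeed, it is analytic and tends to $+\infty$ at both ends. If it had a local maximum, it would take some value $V_0$ at four points. But $\Delta(V-V_0)$ is a quartic in $r$ with no cubic term, so it cannot have four positive roots.

**Lemma 6.** *Let $u$ solve (2.4) on $J$, and put $\mathcal E=\|g\|+\sum_{y\in\partial J}(|u|+|u_y|)(y)$. Then $|u_y|\preceq\mathcal E$ and $|u|\preceq d\,\mathcal E$ on $J$. Moreover, $|u|\preceq\mathcal E$ on any subinterval of $y$-length at least $1$ where $V\le-\frac18$.*

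*Proof.* Let $E=(|u_y|^2+\max(V,0)|u|^2)^{1/2}$. Where $V\ge0$ and $V_y\ge0$, we have $(E^2)_y\ge-2|g|E$. If both conditions hold on $[y,y_\infty]$, then
$$|u_y(y)|\le E(y_\infty)+\|g\|. \tag{4.2}$$
The symmetric estimate holds from $y_H$. These two bounds cover all of $J$ except the interval where $V<0$, and they control $u_y$ at the ends of that interval.

For the rest of the proof we may take $u$ and $g$ real. On the interval where $V<0$, put $w=u_y-\int_{y_H}^yg$, so that $w_y=|V|u$. Suppose $w$ had an interior maximum exceeding $\|g\|$. At that point $u=0$ and $u_y>0$, so $w$ would increase immediately to the right. This is impossible, and the same argument applies to $-w$. Thus $|u_y|\preceq\mathcal E$ on $J$.

On a unit interval where $V\le-\frac18$, either $u$ has a zero, or
$$\tfrac18\min|u|\le\Big|\int Vu\,dy\Big|\le2\sup|u_y|+\|g\|.$$
This proves the last assertion.

Since $|dy/d\xi|\le4/\zeta$, integrating $u_y$ from the end of $J$ in the same half of $I$ gives
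$$|u|\preceq\log(3+\zeta/\varepsilon)\,\mathcal E .$$
We also have $|u|\preceq\mathcal E$ at $y=0$. To see this, suppose first that $\varepsilon_H$ and $\varepsilon_\infty$ are both below a small absolute constant. Then $\kappa$ and $K=\sigma+\omega(r^2-r_+^2)$ are small on $0\le y\le1$, so $V\le-\frac18$ there. Otherwise one end of $J$ is at $y$-distance $\preceq1$ from $y=0$. Integrating from $y=0$ now gives $|u|\preceq\log(3+1/\zeta)\,\mathcal E$. ∎

Now let $W\in C^\infty(I)$ and $f=PW$. Put
$$\alpha_\infty=\varepsilon_\infty^{1/2}|W(0)|,\qquad \alpha_H=\varepsilon_H^{1/2}|W(\xi_+)|.$$
Lemma 5, (2.7) and (4.1) give $\mathcal E\preceq\alpha_H+\alpha_\infty+\|f\|_{Y_2}$. Lemma 6 then bounds $W$ and $W_\xi$ on $J$. Differentiating (2.2) gives, on $J$,
$$\varrho^2|\partial_\xi^{i+2}W|\preceq\varrho|\partial_\xi^{i+1}W|+\sum_{k\le i}|\partial_\xi^kW|+|\partial_\xi^if| .$$
By induction on $J$, and Lemma 5 on the end zones,
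$$\|W\|_{X_j}\preceq\alpha_H+\alpha_\infty+\|f\|_{Y_{j+2}}. \tag{4.3}$$
It remains to bound $\alpha_H$ and $\alpha_\infty$.

### 4.3. Frequencies very close to the horizon threshold

**Lemma 7.** *If $|\sigma|\le\kappa\Lambda^{-n}$, then $\alpha_H\preceq\alpha_\infty+\|f\|_{Y_2}$.*

*Proof.* Here $\kappa\le\varepsilon_H\le2\kappa$. We may normalize $|W(\xi_+)|=r_+$. Then $\alpha_H$ is comparable to $\kappa^{1/2}$, and $v=|R|=\xi|W|$ equals $1$ at the horizon.

Put $s=r-r_+$, and let $s_0$ be its value at $y_H$. Then $\kappa\Lambda^{-n}\le s_0\le10\kappa\Lambda^{-n}$. We may assume $\|f\|_{Y_2}\le\Lambda^{-N'}\kappa^{1/2}$ for a large fixed $N'$, since otherwise there is nothing to prove. For $N'$ large this gives $|f|_1\le1$ on the horizon end zone, and
$$\int_{s_0}^{\kappa/2}|F|\,ds\le\kappa\Lambda^{-n},\qquad \|g\|\le\tfrac14\kappa^{1/2}.$$

From $\sqrt\lambda\ge|m|-|\omega|$ and $|m|\ge2r_+|\omega|-|\sigma|$ we get $(1+2\kappa)|\omega|\le\sqrt\lambda+|\sigma|$. Also $K=\sigma+\omega s(s+2r_+)$ and $\Delta=s(s+2\kappa)$. So for $s_0\le s\le\kappa/2$,
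$$\frac{|K|}{\sqrt\Delta}\le\frac2{\sqrt5}\sqrt\lambda+2\Lambda^{-n/2},\qquad \frac{K^2}\Delta\le\lambda+20\Lambda^{-n}\le\lambda+\frac1{20}.$$
Hence $(\Delta v')'\ge-v/20-|F|$ on this interval, as long as $v>0$.

At $s_0$, Lemma 5 gives $|v-1|\le C\Lambda^{2-n}$ and $\Delta|v'|\le C\kappa\Lambda^{2-n}$. Let $v^*(s)=\max_{[s_0,s]}v$. Integrating and using $\Delta\ge2\kappa s$, we find
$$v'\ge-\frac{v^*}{40\kappa}-\frac{C\Lambda^{2-n}}s .$$
Integrate once more, from a point where $v^*$ is attained. For large $n$,
$$v\ge\tfrac{79}{80}v^*-Cn\Lambda^{2-n}\log\Lambda\ge0.95\,v^*\ge0.9 .$$
So $v$ stays positive up to $s=\kappa/2$. At that point $v'\ge-v/(20\kappa)$ and $\Delta=\frac54\kappa^2$. Therefore
$$V\le\tfrac1{20}+\tfrac15-\tfrac14=0,\qquad |u|_y=\Delta^{1/4}\Big(\sqrt\Delta\,v'+\frac{r-1}{2\sqrt\Delta}\,v\Big)\ge\tfrac12\kappa^{1/2}.$$

Now move to the right. While $V\le0$ we have $|u|_{yy}\ge-|g|$, so $|u|_y\ge\frac14\kappa^{1/2}$ persists up to the last point of $J$ at which $V\le0$. Beyond that point $V$ is positive and increasing. So (4.2) and Lemma 5 give
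$$\tfrac14\kappa^{1/2}\le E(y_\infty)+\|g\|\preceq\alpha_\infty+\|f\|_{Y_2}.\qquad∎$$

Let $N$ be the exponent implicit in Lemma 7, and put $n_1=\max(n,2N+2)$. Suppose $|\sigma|\le\kappa\Lambda^{-n_1}$. Then (2.3) gives
$$\alpha_\infty^2\le\Lambda^{-n_1}\alpha_H^2+\|f\|_{Y_0}\|W\|_{X_0}\le\tfrac12\alpha_\infty^2+\tfrac12\|f\|_{Y_2}^2+\|f\|_{Y_0}\|W\|_{X_0}.$$
Together with Lemma 7, (4.3) and Young's inequality, this yields $\alpha_H+\alpha_\infty\preceq\|f\|_{Y_2}$.

### 4.4. The remaining frequencies

Let $|\sigma|>\kappa\Lambda^{-n_1}$. Then $\varepsilon_H\asymp|\sigma|$ and $\varepsilon_\infty\asymp\omega$. By Lemma 5, each of $u_H$ and $u_\infty$ has Cauchy data $\preceq1$ at its own end of $J$. We claim that
$$1+|A|\preceq|B|. \tag{4.4}$$

For $\sigma>0$ this follows from (2.6). For $\sigma<0$ we have $|A|\ge1$. Proposition 4 then proves (4.4) whenever $\omega\ge\Lambda^{-n_2}$, for any fixed $n_2$.

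Suppose $\sigma<0$ and $\omega<\Lambda^{-n_2}$. The interval $100\Lambda\le r\le(100\omega)^{-1}$ lies in $J$, and $V\le-\frac18$ on it. Its $y$-length $2L$ is at least $\log(10^{-4}\Lambda^{n_2-1})$. Since $|B|\le|A|$, Lemma 6 gives $|u_H|+|\partial_yu_H|\preceq|A|$ on this interval. Comparison with $\cosh(y/3)$ improves this to $|u_H|\preceq e^{-L/3}|A|$ at its midpoint. Evaluating the flux there,
$$1=\operatorname{Im}(\bar u_H\,\partial_yu_H)\preceq e^{-L/3}|A|^2,$$
with an exponent independent of $n_2$. For $n_2$ large this forces $|A|\ge2$. Then $|B|^2=|A|^2-1\ge\frac12|A|^2$, which proves (4.4).

By (2.6), (4.4) and Lemmas 5 and 6,
$$|W_H|+|W_\infty|\preceq|B|\,\varrho^{-1/2}d\qquad\text{on the interior of }I .$$
Let $R=e^{i\Phi}\xi W$. Then $[R_H,R]'=R_HF$. This Wronskian tends to $0$ at the horizon, and its modulus tends to $2|B|\omega^{1/2}|W(0)|$ at infinity. Hence
$$2|B|\,\omega^{1/2}|W(0)|\le\int_I|W_H||f|\,d\xi\preceq|B|\,\|f\|_{Y_0}.$$
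Using $[R_\infty,R]$ in the same way gives $|\sigma|^{1/2}|W(\xi_+)|\preceq\|f\|_{Y_0}$.

In all cases, then, $\alpha_H+\alpha_\infty\preceq\|f\|_{Y_2}$, and (4.3) gives the estimate of Proposition 3. In particular $P$ is injective. So the homogeneous solutions that are smooth at the two endpoints are linearly independent. The local smooth solutions from §2 can therefore be matched, and $P$ is surjective. ∎

## 5. Proof of Theorem 1

Assume $a<1$ until Step 5. Fix $m$ and put
$$\Omega=2+|\omega|+|m|,\qquad \omega_\infty=0,\qquad \omega_H=\frac{am}{2r_+},\qquad \delta=\min(1,|\omega|,|\omega-\omega_H|).$$
Then $\delta\le\min(\varepsilon_H,\varepsilon_\infty)$.

**Step 1: summing over angular eigenvalues.** Let $\mathcal P(\omega)$ be the operator (2.2) with $\lambda$ replaced by $\mathcal A$. It acts on smooth functions on $I\times S^2$ with azimuthal number $m$. Define norms $\mathcal X_j,\mathcal Y_j$ like $X_j,Y_j$, with absolute values replaced by $H^j(S^2)$ norms. The weights $\varrho$ and $d$ do not depend on $\lambda$.

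Let $(\lambda_\ell,S_\ell)$, $\ell\ge|m|$, be the normalized eigenpairs of $\mathcal A$, and let $\Lambda_\ell=\Omega+\sqrt{\lambda_\ell}$. The operator $\mathcal A+\Delta_{S^2}$ is multiplication by a function that is $O(\Omega^2)$ with all derivatives. Hence
$$\Lambda_\ell\ge\max(2,\ell),\qquad \|S_\ell\|_{H^{2k}}\le C_k\Lambda_\ell^{2k},\qquad |\langle f,S_\ell\rangle|\le C_k(\Omega/\Lambda_\ell)^{2k}\|f\|_{H^{2k}} .$$
So the estimates of Proposition 3 can be summed absolutely over $\ell$. For real $\omega\ne0$, $\mathcal P(\omega)$ is bijective, and for each $j$ there is $N$ with
$$\|\mathcal P^{-1}f\|_{\mathcal X_j}\le C\Omega^N\|f\|_{\mathcal Y_N}. \tag{5.1}$$

**Step 2: derivatives in $\omega$.** For fixed $a<1$, the weights are locally bounded above and below on $\omega\ne0$. By (5.1) and the resolvent identity, $\mathcal P^{-1}f$ is smooth in $\omega\ne0$.

The operator $\mathcal P$ is quadratic in $\omega$. For $i=1,2$, the operator $\partial_\omega^i\mathcal P$ has order at most one in $\xi$ and order zero in the angles, with smooth $O(\Omega)$ coefficients. Therefore
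$$\|(\partial_\omega^i\mathcal P)W\|_{\mathcal Y_j}\le C\Omega\,\|W\|_{\mathcal X_{j+1}}\int_I\varrho^{-2}d^2\,d\xi\le C\Omega\,\delta^{-1}\|W\|_{\mathcal X_{j+1}} .$$
Here we used $\int_0^\infty(\zeta+\varepsilon)^{-2}\log^2(3+\zeta/\varepsilon)\,d\zeta=C/\varepsilon$. Iterating $\partial_\omega\mathcal P^{-1}=-\mathcal P^{-1}(\partial_\omega\mathcal P)\mathcal P^{-1}$ gives, with $N=N(j,k)$,
$$\|\partial_\omega^k\mathcal P^{-1}f\|_{\mathcal X_j}\le C\Omega^N\delta^{-k}\|f\|_{\mathcal Y_N}. \tag{5.2}$$

**Step 3: identifying the solution.** Let $\chi(t_*)$ be smooth, equal to $0$ near $t_*\le0$ and to $1$ near $t_*\ge1$. Put
$$\Psi=r\chi\psi,\qquad f=r(r^2+a^2\cos^2\theta)\,\Box(\chi\psi).$$
The source $f$ is supported in $\{0\le t_*\le1,\ r\le r_0+2\}$. By local energy estimates, each $C^k$ norm of $f$ is at most $C\mathcal I_N$ for some $N$, uniformly in $a$.

On $r\ge4$, the squared length of $d(\tau-1/r)$ has the sign of $-2(r^2+a^2)r^{-2}+\Delta r^{-4}+a^2\sin^2\theta<0$. So $\tau-1/r$ is a time function there. By finite speed of propagation, $\Psi=0$ for $\tau\le-C$.

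Let $\hat\Psi_m=\int e^{i\omega\tau}\Psi_m\,d\tau$. By (S), this is smooth on $r_+\le r<\infty$ and continuous in $\operatorname{Im}\omega\ge0$, and it solves $\mathcal P\hat\Psi_m=\hat f_m$.

Fix $\ell$ and a real $\omega_0\ne0$. The simple eigenvalue $\lambda_\ell$ and its Riesz projection extend analytically near $\omega_0$. Let $W$ be the corresponding coefficient of $\hat\Psi_m$. Then $R=e^{i\Phi}\xi W$ solves the homogeneous radial equation for large $r$. If $\operatorname{Im}\omega>0$, then $R$ is bounded as $r\to\infty$, because $\psi$ is bounded. By (O), $R$ is a multiple of the outgoing solution for large $r$.

By continuity the same holds at $\omega_0$, so $W\in C^\infty(I)$ there. Hence $\hat\Psi_m=\mathcal P^{-1}\hat f_m$ for real $\omega\ne0$.

The function $\hat f_m$ and its derivatives decay rapidly in $\Omega$, and $\int_I\varrho^{-1/2}d\,d\xi\le C$. So (5.2) gives, for every $j,k,L$ and some $N$,
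$$\|\partial_\omega^k\hat\Psi_m\|_{\mathcal X_j}\le C\,\mathcal I_N\,\Omega^{-L}\delta^{-k}. \tag{5.3}$$

**Step 4: Fourier inversion.** We use the following real-axis analogue of the tail estimate in [CDY, §2.3].

*Let $\mathsf m>0$ be nonincreasing on $(0,\infty)$, with $\int_0^\eta\mathsf m\le C\eta\,\mathsf m(\eta)$ for all $\eta$. If $|\partial_\omega^kG|\le\langle\omega\rangle^{-2}\delta^{-k}\mathsf m(\delta)$ for $k\le2$, then*
$$\Big|\int e^{-i\omega\tau}G\,d\omega\Big|\le C|\tau|^{-1}\mathsf m(1/|\tau|)\qquad(|\tau|\ge2). \tag{5.4}$$

To prove it, cut off smoothly at distance between $1/|\tau|$ and $2/|\tau|$ from the two thresholds. The near part is at most $C\int_0^{2/|\tau|}\mathsf m$. Two integrations by parts bound the far part by
$$C\tau^{-2}\,\mathsf m(1/|\tau|)\int_{\delta\ge1/|\tau|}\delta^{-2}\langle\omega\rangle^{-2}d\omega .$$
Both bounds have the required size.

We apply (5.4) twice at a fixed point $\xi$. The operator $Z$ contributes only powers of $\omega$ and angular derivatives, which (5.3) and Sobolev embedding absorb. We omit it from the notation.

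First take $G=\partial_\xi^j\hat\Psi_m$ and $\mathsf m(\delta)=\log(3+\min\{\zeta/\delta,1/\zeta\})$. Since $\varrho\ge\zeta$ and $d\le\mathsf m(\delta)$,
$$|\partial_\xi^j\Psi_m|\le C\,\mathcal I_N\langle m\rangle^{-2}\,\tau^{-1}\zeta^{-j-\frac12}\log(3+\min\{\zeta\tau,1/\zeta\}). \tag{5.5}$$

Next let $\omega_\star\in\{\omega_\infty,\omega_H\}$ be the threshold of the endpoint nearer to $\xi$. Take $G=(\omega-\omega_\star)^j\partial_\xi^j\hat\Psi_m$. We have
$$\delta\le|\omega-\omega_\star|\le C\Omega\varrho,\qquad \varrho^{-1/2}d\le C\delta^{-1/2}.$$
So (5.4) applies with $\mathsf m(\delta)=\delta^{-1/2}$. For $|\tau|\le2$ we use the $L^1$ norm of $G$ instead. This gives
$$|\partial_\tau^j(e^{i\omega_\star\tau}\partial_\xi^j\Psi_m)|\le C\,\mathcal I_N\langle m\rangle^{-2}\langle\tau\rangle^{-1/2}.$$
Integrating $j$ times from $\tau=-C$, where $\Psi$ vanishes, we obtain for all $\tau$
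$$|\partial_\xi^j\Psi_m|\le C\,\mathcal I_N\langle m\rangle^{-2}\langle\tau\rangle^{j-\frac12}. \tag{5.6}$$

Use (5.5) when $\zeta\tau\ge1$ and (5.6) otherwise, and sum over $m$. Since $\Psi=r\psi$ for $\tau\ge2$, this proves the theorem for $a<1$, with constants independent of $a$.

**Step 5: the extremal limit.** Given data for $a=1$, restrict them to $r\ge r_+(a)$ and solve on the background with parameter $a<1$. In the coordinates $(t_*,r,\theta,\varphi)$ the metric depends smoothly on $a$ up to $a=1$. Local energy estimates bound the solutions uniformly in every $C^k$ on bounded $t_*$-intervals.

As $a\uparrow1$, any subsequential limit solves the extremal problem and is smooth up to $r=1$. By uniqueness it equals $\psi$. So (5.5), (5.6) and the theorem pass to the limit for $r>1$, and hold at $r=1$ by continuity. ∎

## 6. Proof of Theorem 2

Let $a=1$ and, by conjugation, $m\ge2$. Put $x=r-1$, $y=\log x$ and $\omega_0=m/2$. At $\omega_0$ the lowest eigenpair $(\lambda_0,S)$ of $\mathcal A$ satisfies $\lambda_0\le m(m+1)-\frac34m^2$. So we can define $\nu>0$ by
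$$\nu^2=m^2-\lambda_0-\tfrac14\ge\tfrac34m^2-m-\tfrac14>0 .$$

For $\omega=\omega_0+i\eta$ with small $\eta>0$, project $\hat\Psi_m$ onto the analytic continuation of this eigenspace. This gives solutions $W_\eta$ and $u_\eta$ of (2.2) and (2.4), with $\sigma=2i\eta$ and
$$V_\eta=(\omega x+2\omega+2i\eta/x)^2-\lambda(\omega)-\tfrac14 .$$
The source $g_\eta$ is $O(x^{1/2})$, vanishes for large $x$, and converges locally uniformly to $g_0$. By (5.6),
$$|\partial_\xi^jW_\eta|\le C_j\eta^{-j-\frac12}. \tag{6.1}$$
As in Step 3, $u_\eta$ is a multiple of the outgoing solution for large $x$.

**The functional.** Let $u_\infty=x^{1/2}R_\infty$ be the outgoing solution at $\eta=0$. Since $V_0=\nu^2+O(x)$ near $x=0$, both $u_\infty$ and $\partial_yu_\infty$ are bounded there. Define
$$\mathfrak h_m=\int u_\infty g_0\,dy .$$
This is linear and continuous in the data.

The function $\psi^*=e^{i\omega_0t}R_\infty(r)\overline{S(\theta,\phi)}$ solves the wave equation. For data supported in $4<r<5$, we have $\mathfrak h_m=\int\psi^*\,\Box(\chi\psi)\,d\mathrm{vol}$. By Green's formula this is the symplectic pairing of the data with $\psi^*$. The restriction of $\psi^*$ to that part of the initial surface is not identically zero. So the functional is nonzero.

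Assume from now on that $\mathfrak h_m\ne0$.

**The threshold expansion.** For $r\le3$ we have $|e^{i\Phi}|\le1$. So (6.1) gives $|u_\eta(x)|\le C(x/\eta)^{1/2}$ there, and the Cauchy data of $u_\eta$ at $x=\eta$ are bounded.

For any fixed $x_1$, we have $V_\eta-\nu^2=O(x+\eta/x)$ on $\eta\le x\le x_1$. This is uniformly integrable in $y$. By Gronwall's inequality, $u_\eta$ and $\partial_yu_\eta$ are uniformly bounded on that range. Hence
$$c_\pm^\eta=\tfrac12x^{\mp i\nu}\Big(u_\eta\pm\frac{\partial_yu_\eta}{i\nu}\Big)\qquad\text{satisfy}\qquad \partial_yc^\eta_\pm=O(x^{1/2}+\eta/x). \tag{6.2}$$

Every sequence $\eta\to0$ has a subsequence along which $\eta^{i\nu}\to z$, and $u_\eta(x)\to u_0(x)$ and $u_\eta(\eta X)\to U(X)$ in $C^1_{\rm loc}(0,\infty)$.

The limit $u_0$ solves $\partial_y^2u_0+V_0u_0=g_0$ and is a multiple of $u_\infty$ for large $x$. By (6.2),
$$u_0=l_+x^{i\nu}+l_-x^{-i\nu}+o(1)\qquad(x\to0),$$
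with the corresponding expansion of $\partial_yu_0$. If $l_+=l_-=0$, the Wronskian of $u_\infty$ and $u_0$ would vanish at both ends, giving $\mathfrak h_m=0$. So $(l_+,l_-)\ne(0,0)$.

The limit $U$ is bounded as $X\to0$ and solves
$$(X\partial_X)^2U+(\nu^2+4im/X-4/X^2)U=0 .$$
Therefore $U=c_*X^{1/2}\mathsf W_{im,i\nu}(4/X)$, where $\mathsf W$ is Whittaker's function; all other solutions grow exponentially as $X\to0$. By [DLMF, §13.14(iii)], as $X\to\infty$,
$$U=c_*(k_+X^{i\nu}+k_-X^{-i\nu})+o(1),\qquad k_\pm=\frac{4^{\frac12\mp i\nu}\,\Gamma(\pm2i\nu)}{\Gamma(\frac12\pm i\nu-im)}\ne0,$$
and this expansion may be differentiated. Integrate (6.2) from $\eta X$ to $x$. Let $\eta\to0$, and then let $X\to\infty$ and $x\to0$. We obtain
$$l_\pm=c_*k_\pm z^{\mp1}. \tag{6.3}$$
In particular $c_*\ne0$.

**The horizon.** The proof of Lemma 5 applies at the horizon with $\varepsilon=2\eta$. Indeed, $\beta=4\eta$ at the endpoint, and $\operatorname{Re}\beta=p_\zeta+2\xi^2\operatorname{Im}K\ge0$ nearby.

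If $\eta^{1/2}W_\eta|_{r=1}\to0$ along a sequence, that lemma would make $U$ vanish for small $X$. This contradicts $c_*\ne0$. So $w=\xi W_\eta$ satisfies $|w|\ge c_0\eta^{-1/2}$ at $r=1$, for some $c_0>0$ and all small $\eta$.

Near the horizon, $(x^2w')'-2iKw'-iK'w-\lambda w$ is bounded in every $C^k$, uniformly in $\eta$. Differentiating $j$ times at $x=0$ gives
$$-4\eta\,w^{(j+1)}=\big(j(j+1)-\lambda-2i(2j+1)\omega\big)w^{(j)}-2ij^2\omega\,w^{(j-1)}+O(1).$$
The coefficient of $w^{(j)}$ tends to a non-real number. By (6.1) and induction, $|w^{(j)}|\ge c_j\eta^{-j-1/2}$ at $r=1$, with $c_j>0$.

If $\|\partial_r^j\psi_m|_{r=1}\|_{L^2(S^2)}$ were $o(\tau^{j-1/2})$, its Laplace transform would give $w^{(j)}=o(\eta^{-j-1/2})$ at $r=1$. This proves the first assertion.

**Compact sets.** Suppose $\|\psi_m\|_{L^2([r_1,r_2]\times S^2)}=o(1/\tau)$, and let $s=e^{\pi/(2\nu)}$. By dominated convergence in the variable $\eta\tau$,
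$$\hat\Psi_m(\omega_0+i\eta)-\hat\Psi_m(\omega_0+is\eta)\to0\qquad\text{in }L^2([r_1,r_2]\times S^2).$$
The two eigenprojections differ by $O(\eta)$, while $\hat\Psi_m=O(\eta^{-1/2})$. So along a common subsequence, $u_\eta$ and $u_{s\eta}$ have limits that agree on an interval. These limits solve the same ODE, so they agree everywhere.

By (6.3), $l_+/l_-=(k_+/k_-)z^{-2}\ne0$. Replacing $\eta$ by $s\eta$ replaces $z$ by $iz$, which changes the sign of this ratio. This contradiction proves the second assertion. ∎

## References

- [AAG] Y. Angelopoulos, S. Aretakis, D. Gajic, *Late-time tails and mode coupling of linear waves on Kerr spacetimes*, Adv. Math. 417 (2023).
- [AKU] Y. Angelopoulos, C. Kehle, R. Unger, *The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold*, arXiv:2603.10378.
- [AMPW] L. Andersson, S. Ma, C. Paganini, B. Whiting, *Mode stability on the real axis*, J. Math. Phys. 58 (2017).
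- [Ar1] S. Aretakis, *Decay of axisymmetric solutions of the wave equation on extreme Kerr backgrounds*, J. Funct. Anal. 263 (2012).
- [Ar2] S. Aretakis, *Horizon instability of extremal black holes*, Adv. Theor. Math. Phys. 19 (2015).
- [CDY] T. J. Christiansen, K. Datchev, M. Yang, *From resolvent expansions at zero to long time wave expansions*, arXiv:2408.03234.
- [CGZ] M. Casals, S. Gralla, P. Zimmerman, *Horizon instability of extremal Kerr black holes: nonaxisymmetric modes and enhanced growth rate*, Phys. Rev. D 94 (2016).
- [CLMR] A. Castro, J. Lapan, A. Maloney, M. Rodriguez, *Black hole scattering from monodromy*, Class. Quantum Grav. 30 (2013).
- [Da] M. Dafermos, *The stability problem for extremal black holes*, Gen. Relativ. Gravit. 57 (2025).
- [DLMF] NIST Digital Library of Mathematical Functions.
- [DRS] M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, *Decay for solutions of the wave equation on Kerr exterior spacetimes III*, Ann. of Math. 183 (2016).
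- [FGW] A. J. Fang, E. Giorgi, J. Wan, *Wave decay and horizon instability on strongly charged extremal Kerr–Newman black holes*, arXiv:2606.29956.
- [GA] K. Glampedakis, N. Andersson, *Late-time dynamics of rapidly rotating black holes*, Phys. Rev. D 64 (2001).
- [Ga1] D. Gajic, *Azimuthal instabilities on extremal Kerr*, arXiv:2302.06636.
- [Ga2] D. Gajic, *Charged scalar fields on Reissner–Nordström spacetimes I*, arXiv:2603.28874.
- [Hi] P. Hintz, *A sharp version of Price's law for wave decay on asymptotically flat spacetimes*, Comm. Math. Phys. 389 (2022).
- [Ol] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
- [PV] O. Petersen, A. Vasy, *Dual modes in Kerr spacetimes and the Whiting transform: mode stability revisited*, arXiv:2608.26034.
- [SR] Y. Shlapentokh-Rothman, *Quantitative mode stability for the wave equation on the Kerr spacetime*, Ann. Henri Poincaré 16 (2015).
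- [TdC] R. Teixeira da Costa, *Mode stability for the Teukolsky equation on extremal and subextremal Kerr spacetimes*, Comm. Math. Phys. 378 (2020).
- [Wh] B. Whiting, *Mode stability of the Kerr black hole*, J. Math. Phys. 30 (1989).
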